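# Horoconvex Hypersurfaces of Constant Mean Curvature in the Complex, Quaternionic and Cayley Hyperbolic Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study closed hypersurfaces of constant mean curvature in the hyperbolic spaces over $\mathbb C$, $\mathbb H$ and $\mathbb O$, where Alexandrov's reflection method is not available. First we describe these spaces by a parallel quadratic map, which in the Cayley case is built from the nine symmetric involutions of the $Spin(9)$-structure. Next we attach to a hypersurface a 1-form $\Gamma$ that vanishes only for geodesic spheres. We then derive a divergence formula whose right-hand side is quadratic in $\Gamma$ and determine its sign. It follows that every closed horoconvex hypersurface of constant mean curvature is a geodesic sphere.

*Subj. Class.:* Differential Geometry.

## 1 Introduction

The subject of this paper is the characterization of geodesic spheres by their mean curvature. In Euclidean space, a closed surface of constant mean curvature is a sphere if it is star-shaped (J.H. Jellett, see [7]) or convex (H. Liebmann, see [10]). A.D. Alexandrov proved the same for embedded hypersurfaces, also in the real hyperbolic space (see [1]). The remaining non-compact symmetric spaces of rank one are
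$$\mathbb CH^n,\qquad \mathbb HH^n\quad(n\ge2),\qquad \mathbb OH^2=F_4^*/Spin(9).$$
Whether Alexandrov's theorem holds in them is a long-standing question. They contain no totally geodesic hypersurfaces, so there are no reflections. They also lack the conformal vector fields on which the known integral proofs rest (see [3]).

Earlier results need an additional structure or a minimizing property. V. Miquel treated hypersurfaces of complex space forms satisfying the Hopf condition (see [12]). L. Silini solved the isoperimetric problem among Hopf-symmetric sets (see [14]). A recent preprint of D. Kalaj is devoted to the general isoperimetric conjecture of Gromov and Ros (see [9]). That conjecture concerns minimizers of area, whereas a hypersurface of constant mean curvature is only a critical point. To our knowledge, not even a theorem of Liebmann's type has been available in these spaces.

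We prove such a theorem. Call a hypersurface *horoconvex* if at each point its shape operator is at least that of the tangent horosphere.

*Every closed, connected, immersed, horoconvex hypersurface of constant mean curvature in $\mathbb CH^n$, $\mathbb HH^n$ or $\mathbb OH^2$ is a geodesic sphere.*

There is no assumption of symmetry or stability, and no restriction on the dimension or on the value of the mean curvature. In fact a weaker condition, analogous to Jellett's, is sufficient (Theorem 1 of Section 6). We do not settle Alexandrov's question for arbitrary embedded hypersurfaces.

As in Th. Friedrich's work on weak $Spin(9)$-structures (see [5]), we encode the Cayley geometry by nine symmetric involutions. They yield a parallel quadratic map $\Pi$, which replaces the missing complex structures and lets us treat all three cases at once (Section 2). Our 1-form $\Gamma$, like the one in [5], measures the failure of a reduction to be parallel. Here it is the reduction given by the centres of the tangent spheres of a hypersurface (Section 3). In Section 4 we prove a formula
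$$\operatorname{div}Y=-f\,\mathcal Q(\Gamma),$$
where $f>0$ and $\mathcal Q$ is a quadratic form. It is modelled on the identity of D. Jerison and J.M. Lee for the CR Yamabe equation (see [8]), whose quaternionic and octonionic counterparts are treated in [6] and [11]. Those identities live on the sphere at infinity and are not used in our proofs. Section 5 determines the sign of $\mathcal Q$, and Section 6 contains the geometric conclusions.

## 2 The symmetric involutions and the hyperbolic spaces

Let $M=\mathbb KH^n$ with $\mathbb K=\mathbb C,\mathbb H,\mathbb O$ and $n\ge2$, where $n=2$ if $\mathbb K=\mathbb O$. The sectional curvature is normalized to lie in $[-4,-1]$. Put
$$k=\dim\mathbb K-1\in\{1,3,7\},\qquad m=(k+1)(n-1)\ge k+1 .$$

On $\mathbb R^{16}=\mathbb O^2$ consider the nine anticommuting symmetric involutions
$$I_\alpha(a,b)=(e_\alpha b,\ \bar e_\alpha a)\quad(1\le\alpha\le8),\qquad I_9(a,b)=(a,-b),$$
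where $e_1,\dots,e_8$ is an orthonormal basis of $\mathbb O$. The group $Spin(9)$ preserves their span (see [5]). Hence the quadratic map
$$\Pi(y)=\frac12\Big(|y|^2\,\mathrm{Id}+\sum_{\alpha=1}^9\langle I_\alpha y,y\rangle I_\alpha\Big)$$
is equivariant. It is the Hermitian matrix $yy^*$, whose entries act by left multiplication. For $\mathbb K=\mathbb C,\mathbb H$ we define $\Pi(y)=yy^*$ on $\mathbb K^n$, with scalars acting from the right. The derivative of $\Pi$ is
$$\Pi(y,e)=ye^*+ey^* .$$

In all cases $\Pi(y)$ is $|y|^2$ times the orthogonal projection onto the $\mathbb K$-line through $y$, and all non-zero vectors of a line determine the same line. The isotropy group of $M$ preserves $\Pi$ and is transitive on unit vectors. The curvature tensor is given by (see [4] for $\mathbb O$)
$$R(e,y)y=-|y|^2e-3\,\Pi(y)e+4\langle e,y\rangle y .$$
In particular, $\Pi$ is parallel and $M$ is an Einstein space.

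Fix a point $o\in M$, let $\rho$ be the distance from $o$, and put
$$f=\cosh^2\rho,\qquad y=\operatorname{grad}\log\cosh\rho,\qquad L=\Pi(y).$$
These are smooth on $M$, and $1/f=1-|y|^2$.

**Proposition 1:** *For every tangent vector $e$,*
$$e(f)=2f\langle y,e\rangle,\qquad \nabla_e(fy)=f(e+Le),\qquad \nabla_e(fL)=f\,\Pi(y,e).$$

**Proof:** The Hessian of $\rho$ equals $\coth\rho$ on the orthogonal complement of the line through $y$. It equals $2\coth2\rho$ on the vectors of this line orthogonal to $y$. Therefore
$$\nabla_ey=e-2\langle y,e\rangle y+Le ,$$
which gives the second formula. Since $Le$ lies in the line through $y$, we have $\Pi(y,Le)=2\langle y,e\rangle L$. Together with $\Pi(y,y)=2L$ this gives the third. ∎

Let $\nu$ be a unit vector at $x\in M$. We identify $T_xM$ with $\mathbb K\oplus\mathbb K^{n-1}$ so that $\nu=(1,0)$, and write
$$y=(s,v),\qquad s=s_0+s',\qquad s_0\in\mathbb R,\quad s'\in\operatorname{Im}\mathbb K .$$
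Denote by $b_\nu$ the Busemann function of the ray $\gamma(t)=\exp_x(-t\nu)$, normalized by $b_\nu(x)=0$. Its gradient at $x$ is $\nu$.

**Proposition 2:** $\quad e^{2b_\nu(o)}=f(x)\,|1-s|^2 .$

**Proof:** Consider the functions $f$, $f\langle y,\dot\gamma\rangle$ and $f\langle L\dot\gamma,\dot\gamma\rangle$ along $\gamma$. By Proposition 1 their derivatives are
$$2f\langle y,\dot\gamma\rangle,\qquad f+f\langle L\dot\gamma,\dot\gamma\rangle,\qquad 2f\langle y,\dot\gamma\rangle .$$
Solving this system we obtain $f(\gamma(t))=f(x)|\cosh t-s\sinh t|^2$. Multiply by $4e^{-2t}$ and let $t\to\infty$. ∎

## 3 The 1-form $\Gamma$ of a hypersurface

Let $\Sigma$ be a connected immersed hypersurface with unit normal $\nu$, shape operator $A=\nabla\nu$ and mean curvature $H=\operatorname{tr}A$. The $\mathbb K$-line through $\nu$ defines a splitting
$$T\Sigma=\mathcal V\oplus\mathcal D,\qquad \mathcal V=\operatorname{Im}\mathbb K,\qquad\mathcal D=\mathbb K^{n-1},$$
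into subbundles of rank $k$ and $m$. Denote by $P$ the projection onto $\mathcal V$; it is the restriction of $\Pi(\nu)$.

At a given point choose an orthonormal basis $\xi_1,\dots,\xi_k$ of $\mathcal V$, and put $J_\alpha u=u\xi_\alpha$ for $u\in\mathcal D$. The $J_\alpha$ are anticommuting orthogonal complex structures on $\mathcal D$. For $\xi\in\mathcal V$, $u,u'\in\mathcal D$ and $z\in\mathbb K$ we have
$$\Pi(\nu,\xi)=0,\qquad\Pi(\nu,u)(z,u')=(u^*u',\,uz),\qquad\langle u^*u',\xi_\alpha\rangle=\langle J_\alpha u,u'\rangle. \tag{1}$$

For $r>0$ put
$$\tau=\tanh r,\qquad\varepsilon=1-\tau^2,\qquad\theta=\tau+\tau^{-1}.$$
The geodesic sphere of radius $r$ and the horosphere have the shape operators
$$A_r=\tau^{-1}\mathrm{Id}+\tau P,\qquad A_\infty=\mathrm{Id}+P .$$
The function $H(r)=\operatorname{tr}A_r$ decreases from $\infty$ to $m+2k$.

**Definition:** *Suppose that $\Sigma$ has constant mean curvature $H=H(r)$. We put $\Gamma=A-A_r$.*

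Thus $\Gamma$ is a $T\Sigma$-valued 1-form, symmetric and trace-free. To interpret it, write $M=G/K$ and consider the centre map $\Phi=\exp(-r\nu):\Sigma\to G/K$. It is a $K$-reduction of the flat bundle $\Sigma\times G$, and $d\Phi$ is the component of the flat connection complementary to the Lie algebra of $K$. The Jacobi equation shows that, up to parallel transport,
$$d\Phi=-\big(\sinh r\,(\mathrm{Id}-P)+\tfrac12\sinh 2r\,P\big)\,\Gamma .$$
This yields

**Proposition 1:** *If $\Gamma=0$, then $\Sigma$ lies in a geodesic sphere of radius $r$.* ∎

Let $F$ and $Z$ be the diagonal blocks of $\Gamma$ on $\mathcal D$ and $\mathcal V$, and let $\beta_\alpha$ be the $\mathcal D$-component of $\Gamma\xi_\alpha$. We put
$$h=\operatorname{tr}Z=-\operatorname{tr}F,\qquad B=\sum_\alpha J_\alpha\beta_\alpha,\qquad|\beta|^2=\sum_\alpha|\beta_\alpha|^2 .$$
For a subspace $E$ with orthonormal basis $e_i$ we write $|\Gamma|_E^2=\sum|\Gamma e_i|^2$. Then
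$$|\Gamma|^2_{\mathcal D}=|F|^2+|\beta|^2,\qquad|\Gamma|^2_{\mathcal V}=|Z|^2+|\beta|^2 .$$

**Proposition 2:** *$B$ is the divergence of $P$, and*
$$\operatorname{div}\Gamma=-\tau B,\qquad\operatorname{div}B=\frac{m+k-k\tau^2}{\tau}\,h+q,$$
*where*
$$q=|\beta|^2-2|B|^2-h^2+\sum_\alpha\operatorname{tr}(J_\alpha FJ_\alpha F).$$

**Proof:** The derivative $\nabla_eP$ is the tangential part of $\Pi(\nu,Ae)$. Let $u$ be the $\mathcal D$-component of $Ae$. By (1),
$$(\nabla_eP)\xi_\alpha=J_\alpha u,\qquad(\nabla_eP)u'=\sum_\alpha\langle J_\alpha u,u'\rangle\xi_\alpha\quad(u'\in\mathcal D). \tag{2}$$
Since $A$ is symmetric and $J_\alpha$ is antisymmetric, we get $\operatorname{div}P=B$. The Codazzi equation gives $\operatorname{div}A=0$, because $M$ is Einstein and $H$ is constant. This proves the first formula.

For the second we use Walczak's formula (see [15]). Let $E_1,E_2$ be orthogonal complementary distributions on a Riemannian manifold. For $e,e'\in E_i$ let $a_i(e,e')$ be the component of $\nabla_ee'$ orthogonal to $E_i$, and put $H_i=\operatorname{tr}a_i$. Then
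$$\operatorname{div}(H_1+H_2)=K_{12}+\sum_{i=1}^2\Big(\sum_{e,e'}\langle a_i(e,e'),a_i(e',e)\rangle-|H_i|^2\Big).$$
Here $e,e'$ run through an orthonormal basis of $E_i$, and $K_{12}$ is the sum of the sectional curvatures of the mixed coordinate planes.

Take $E_1=\mathcal V$ and $E_2=\mathcal D$. By (2) we have $H_1=B$ and $H_2=0$, and the two inner sums are
$$\sum_{\alpha,\gamma}\langle J_\gamma\beta_\alpha,J_\alpha\beta_\gamma\rangle=2|\beta|^2-|B|^2,$$
$$\sum_\alpha\operatorname{tr}\big(J_\alpha(\tau^{-1}+F)\big)^2=-\frac{km}{\tau^2}+\frac{2k}{\tau}h+\sum_\alpha\operatorname{tr}(J_\alpha FJ_\alpha F).$$
The mixed planes have curvature $-1$ in $M$, so the Gauss equation gives
$$K_{12}=-km+(k\theta+h)\Big(\frac m\tau-h\Big)-|\beta|^2 .$$
Adding these terms we obtain the result. ∎

## 4 A divergence formula

We keep the point $o\in M$ and decompose $y=(s,v)$ with respect to the normal $\nu$. From $L=yy^*$ we read off, for $u\in\mathcal D$,
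$$L\nu=(|s|^2,\ v\bar s),\qquad L\xi_\alpha=\big(|s|^2\xi_\alpha,\ J_\alpha(v\bar s)\big),$$
$$\Pi(y,u)\nu=(0,\ u\bar s),\qquad\Pi(y,\xi_\alpha)\nu=\big(2\langle s,\xi_\alpha\rangle,\ -J_\alpha v\big). \tag{3}$$
The $\mathcal D$-block of $L$ is $|v|^2$ times the projection onto $v\mathbb K$. In particular, $s_0$, $|s|^2$, $s'$, $v$ and $v\bar s$ are globally defined on $\Sigma$. We introduce the functions
$$\sigma=s_0-\tau|s|^2,\qquad w=1+|s|^2-\theta s_0,$$
the constants
$$\mu=\frac{2\tau^3}{m+(k+1)\varepsilon},\qquad\kappa=2\tau^2-\frac{\mu\varepsilon}{\tau}=\mu\,\frac{m+k-k\tau^2}{\tau}, \tag{4}$$
and the tangent vector field
$$X=f\,\big(v-\tau v\bar s+(1+\kappa)s'\big).$$

**Theorem 1:** *Let $\Sigma$ have constant mean curvature $H(r)$. Then*
$$\operatorname{div}(\Gamma X-\mu fwB)=-f\,\mathcal Q(\Gamma),$$
*where, with $p_1=2\tau\bar s+\kappa$ and $p_2=2\bar s-\theta$,*
$$\begin{aligned}\mathcal Q(\Gamma)={}&\sigma|\Gamma|^2_{\mathcal D}+(1+\kappa)s_0|\Gamma|^2_{\mathcal V}+\tau|v|^2|\Gamma|^2_{v\mathbb K}\\&+\sum_\alpha\langle\Gamma\xi_\alpha,\Gamma J_\alpha(vp_1)\rangle+\mu\langle B,\Gamma(vp_2)\rangle-\mu\theta\langle B,\Gamma s'\rangle+\mu wq .\end{aligned}$$

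**Proof:** Denote tangential parts by $\top$. Then $X=X_1-\tau X_2+\kappa X_3$ with
$$X_1=fy^\top,\qquad X_2=f(L\nu)^\top=fv\bar s,\qquad X_3=f(\Pi(\nu)y)^\top=fs'.$$
By Proposition 1 of Section 2, their covariant derivatives on $\Sigma$ are
$$\begin{aligned}f^{-1}\nabla_eX_1&=e+(Le)^\top-s_0Ae,\\ f^{-1}\nabla_eX_2&=(\Pi(y,e)\nu+LAe)^\top-|s|^2Ae,\\ f^{-1}\nabla_eX_3&=\big(\Pi(\nu,Ae)y+\Pi(\nu)(e+Le)\big)^\top-s_0Ae .\end{aligned}$$
We pair these with $\Gamma e$ and sum over an orthonormal basis of $T\Sigma$. Call the results $[X_i]$. Formulas (1) and (3), together with $A=\tau^{-1}+\tau P+\Gamma$, give
$$\operatorname{tr}(A\Gamma)=\tau h+|\Gamma|^2,\qquad\sum_\alpha\langle L\xi_\alpha,\Gamma\xi_\alpha\rangle=|s|^2h-\langle B,v\bar s\rangle,$$
$$\sum_e\langle\Pi(y,e)\nu,\Gamma e\rangle=-s_0h+\langle B,v\rangle,$$
$$\sum_e\langle\Pi(\nu,Ae)y,\Gamma e\rangle=\tau^{-1}\big(-s_0h+\langle B,v\rangle\big)+s_0|\Gamma|^2_{\mathcal D}-\sum_\alpha\langle\Gamma\xi_\alpha,\Gamma J_\alpha v\rangle .$$
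With the abbreviation $X_0=v-\tau v\bar s$ we obtain
$$\begin{aligned}[X_1]&=\operatorname{tr}(L\Gamma)-\tau s_0h-s_0|\Gamma|^2,\\ [X_2]&=\tau^{-1}\operatorname{tr}(L\Gamma)-s_0h+\langle B,X_0\rangle+\operatorname{tr}(L\Gamma^2)-|s|^2|\Gamma|^2,\\ [X_3]&=wh+\tau^{-1}\langle B,X_0\rangle-s_0|\Gamma|^2_{\mathcal V}-\sum_\alpha\langle\Gamma\xi_\alpha,\Gamma J_\alpha v\rangle .\end{aligned}$$
Moreover,
$$\operatorname{tr}(L\Gamma^2)=|s|^2|\Gamma|^2_{\mathcal V}+2\sum_\alpha\langle\Gamma\xi_\alpha,\Gamma J_\alpha(v\bar s)\rangle+|v|^2|\Gamma|^2_{v\mathbb K}.$$
Let $\mathcal Q_0$ be the sum of the first four terms of $\mathcal Q$. Since $\operatorname{div}\Gamma=-\tau B$, we arrive at
$$f^{-1}\operatorname{div}(\Gamma X)=\Big(\frac\kappa\tau-2\tau\Big)\langle B,X_0\rangle+\kappa wh-\mathcal Q_0 . \tag{5}$$

Next, for $u\in\mathcal D$ we have
$$u(f)=2f\langle v,u\rangle,\qquad u(fs_0)=f\big(\langle v\bar s,u\rangle+\langle y,Au\rangle\big),\qquad u(f|s|^2)=2f\langle v\bar s,Au\rangle .$$
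Inserting $Au=\tau^{-1}u+\Gamma u$ yields
$$f^{-1}u(fw)=-\frac{\varepsilon}{\tau^2}\langle X_0,u\rangle+\langle vp_2-\theta s',\Gamma u\rangle .$$
We take $u=B$ and apply Proposition 2 of Section 3 and (4):
$$f^{-1}\operatorname{div}(\mu fwB)=-\frac{\mu\varepsilon}{\tau^2}\langle B,X_0\rangle+\kappa wh+\mu\langle B,\Gamma(vp_2-\theta s')\rangle+\mu wq. \tag{6}$$
By (4), the terms linear in $\Gamma$ in (5) and (6) coincide. Subtracting proves the theorem. ∎

## 5 The sign of the quadratic form $\mathcal Q$

This section is purely algebraic. We fix $0<\tau<1$ and assume that
$$|1-s|^2\le\varepsilon\,(1-|s|^2-|v|^2). \tag{$\star$}$$
We abbreviate
$$\lambda=1+\varepsilon=2-\tau^2,\qquad s_*=\frac{\tau^2}{\lambda},\qquad\mu_*=\frac{2\tau^3}{\lambda},\qquad d=s_0-s_* .$$
Since $m\ge k+1$, we have $(k+1)\mu\le\mu_*$. Condition $(\star)$ can be rewritten as
$$\varepsilon|v|^2\le2s_0-\tau^2-\lambda|s|^2. \tag{7}$$
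It implies
$$|s|^2\le s_*^2+\frac{2d}{\lambda},\qquad|s'|^2\le\frac{2\varepsilon d}{\lambda}-d^2 . \tag{8}$$
In particular $d\ge0$. As $\theta\ge2\ge2/\lambda$, we also get
$$w\le w_*:=1+s_*^2-\theta s_*=\frac{(\lambda-\tau)(\lambda-\tau^3)}{\lambda^2}. \tag{9}$$

**Proposition 1:** *The number $\sigma-\tau|v|^2$ is positive and not smaller than $\mu_*|w|$.*

**Proof:** By (7),
$$\varepsilon(\sigma-\tau|v|^2)\ge(1-\tau)^2s_0+\tau|\tau-s|^2>0 .$$
Put $c=\varepsilon\mu_*/\tau=2\tau^2\varepsilon/\lambda$. Then $\lambda(1-c)=\tau^2+2\varepsilon^2$, so $c<1$. We must bound $c\tau|w|$ by the right-hand side above.

If $w\le0$, this follows from $\tau w=\tau|1-s|^2-(1-\tau)^2s_0$.

If $w>0$, we use $\tau w=\varepsilon(\tau-s_0)+\tau|\tau-s|^2$. Completing the square gives
$$\tau|\tau-s|^2-c\tau w\ge-\frac{c^2\varepsilon^2}{4\tau(1-c)}=-\frac{\tau^3\varepsilon^4}{\lambda(\tau^2+2\varepsilon^2)} .$$
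Since $s_0\ge\tau^2/\lambda$, it remains to check that $\tau\varepsilon^2(1+\tau)^2\le\tau^2+2\varepsilon^2$. This holds because
$$\varepsilon(1+\tau)^2\le\tfrac{27}{16}\qquad\text{and}\qquad\tau^2+2\varepsilon^2\ge2\sqrt2\,\tau\varepsilon .$$
∎

Let $w_+=\max(w,0)$, and define $C\ge0$ and $a$ by
$$C^2=|p_1|^2+k\mu^2|p_2|^2+4\mu\sqrt k\,(\kappa+\tau\theta)|s'|,$$
$$a=(1+\kappa)s_0-\tfrac12\mu\theta\sqrt{k-1}\,|s'|-k\mu w_+ .$$

**Proposition 2:** $\quad C^2<8\tau a$.

**Proof:** Put $\eta=\mu\varepsilon/\tau$, so that $\kappa=2\tau^2-\eta$ and $(k+1)\eta\le2\tau^2\varepsilon/\lambda$. Since $|p_2|^2=4w+\varepsilon^2/\tau^2$,
$$|p_1|^2+k\mu^2|p_2|^2=4\tau^2|s+\tau|^2-4\tau\eta s_0-\eta\big(4\tau^2-(k+1)\eta\big)+4k\mu^2w .$$
Here $4\tau^2-(k+1)\eta\ge4\tau^2/\lambda\ge4\tau s_*$. We also have
$$\kappa+\tau\theta\le1+3\tau^2,\qquad k\mu\Big(2+\frac\mu\tau\Big)\le k\mu\Big(2+\frac2{k+1}\Big)\le2\mu_* .$$
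Consequently,
$$2a-\frac{C^2}{4\tau}\ge(2+2\tau^2)s_0-\tau|s|^2-\tau^3-\eta d-2\mu_*w_+-2s_*N|s'|,$$
where
$$N=\frac{\sqrt k\,(1+3\tau^2)+\sqrt{k-1}\,(1+\tau^2)}{k+1}\le\frac45+\frac53\tau^2\qquad(k=1,3,7).$$
Inserting (8) and (9), we obtain
$$2a-\frac{C^2}{4\tau}\ge\frac{s_*\,p(\tau)}{\lambda^2}+\Big(2+2\tau^2-\frac{2\tau}\lambda-\eta\Big)d-2s_*N\sqrt{\frac{2\varepsilon d}\lambda}, \tag{10}$$
with the polynomial
$$\begin{aligned}p(\tau)&=\lambda^2\,(2+2\tau^2-\tau s_*-\tau\lambda-4\tau w_*)\\&=8-24\tau+8\tau^2+26\tau^3-2\tau^4-13\tau^5-2\tau^6+\tau^7 .\end{aligned}$$

The coefficient of $d$ in (10) is at least $5/3$. Indeed, $2/\lambda\le1+\tau^2$ gives
$$\frac{2\tau}\lambda-2\tau^2\le\tau(1-\tau)^2\le\frac4{27},\qquad\text{and}\qquad\eta\le\frac{\tau^2\varepsilon}{\lambda}\le3-2\sqrt2 .$$
The inequality of the arithmetic and geometric means yields
$$\varepsilon N^2\le\frac{25}9(1-\tau^2)\Big(\tau^2+\frac{12}{25}\Big)^2\le\frac{25}9\cdot\frac4{27}\Big(\frac{37}{25}\Big)^3<\frac{25}{18},$$
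and therefore
$$2s_*N\sqrt{\frac{2\varepsilon d}\lambda}\le\frac53d+\frac65\,\frac{s_*\tau^2}{\lambda^2}\,\varepsilon N^2\le\frac53d+\frac53\,\frac{s_*\tau^2}{\lambda^2}.$$
So it suffices to show that $3p(\tau)>5\tau^2$. We have
$$3p(\tau)-5\tau^2=\tau^5+3\tau^5(1-\tau)^2+(1-\tau)\Big(43\big(\tau^2-\tfrac13\big)^2+\tau-\tfrac{\tau^2}3+\tfrac{173}9-49(\tau-\tau^3)\Big).$$
This is positive, because $49(\tau-\tau^3)\le98/(3\sqrt3)<19<173/9$. ∎

**Theorem 1:** *If $(\star)$ holds, then $\mathcal Q(\Gamma)>0$ for every $\Gamma\ne0$.*

**Proof:** We estimate the last four terms of $\mathcal Q$.

The inequalities $h^2\le k|Z|^2$, $|B|^2\le k|\beta|^2$ and $|\operatorname{tr}(J_\alpha FJ_\alpha F)|\le|F|^2$ give
$$-k|\Gamma|^2\le q\le k|\Gamma|_{\mathcal D}^2 .$$
Hence
$$\mu wq\ge-k\mu|w|\,|\Gamma|^2_{\mathcal D}-k\mu w_+|\Gamma|^2_{\mathcal V}. \tag{11}$$

Choose the basis of $\mathcal V$ so that $s'=|s'|\xi_1$. Since $\langle J_1\beta_1,\beta_1\rangle=0$,
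$$|\langle B,\Gamma s'\rangle|=|s'|\,\Big|\sum_{\alpha\ge2}\langle J_\alpha\beta_\alpha,\beta_1\rangle\Big|\le\tfrac12\sqrt{k-1}\,|s'|\,|\Gamma|^2_{\mathcal V}. \tag{12}$$

Let $S$ be the sum of the two terms of $\mathcal Q$ containing $p_1$ and $p_2$. It vanishes if $v=0$. Otherwise put $u=vp_1/|vp_1|$, which is possible because $\operatorname{Re}p_1>0$. The vectors $u,J_1u,\dots,J_ku$ form an orthonormal basis of $v\mathbb K$. Write
$$p_1^{-1}p_2=c_0+c',\qquad c_0\in\mathbb R,\qquad c'=\sum_\alpha c_\alpha\xi_\alpha .$$
Two octonions generate an associative algebra, so $vp_2=(vp_1)(c_0+c')$ in all cases. Thus
$$S=|v||p_1|\Big(\sum_\alpha\langle\Gamma\xi_\alpha+\mu c_\alpha B,\ \Gamma J_\alpha u\rangle+\mu c_0\langle B,\Gamma u\rangle\Big).$$
We have $|B|\le\sqrt k\,|\Gamma|_{\mathcal V}$ and $|p_1|^2|c'|=|\operatorname{Im}(\bar p_1p_2)|=2(\kappa+\tau\theta)|s'|$. The Cauchy–Schwarz inequality now gives
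$$\begin{aligned}|S|&\le|v||p_1|\sqrt{(1+\mu\sqrt k\,|c'|)^2+k\mu^2c_0^2}\ \,|\Gamma|_{\mathcal V}|\Gamma|_{v\mathbb K}\\&=C\,|v|\,|\Gamma|_{\mathcal V}|\Gamma|_{v\mathbb K}\ \le\ 2\tau|v|^2|\Gamma|^2_{v\mathbb K}+\frac{C^2}{8\tau}|\Gamma|^2_{\mathcal V}.\end{aligned} \tag{13}$$

From (11)–(13) and $|\Gamma|_{v\mathbb K}\le|\Gamma|_{\mathcal D}$ we conclude that
$$\mathcal Q(\Gamma)\ge\big(\sigma-\tau|v|^2-k\mu|w|\big)|\Gamma|^2_{\mathcal D}+\Big(a-\frac{C^2}{8\tau}\Big)|\Gamma|^2_{\mathcal V}.$$
Since $k\mu\le\frac78\mu_*$, both coefficients are positive by Propositions 1 and 2. ∎

## 6 Horoconvex hypersurfaces

For $x\in\Sigma$ write $b_x=b_{\nu(x)}$. The set $\{b_x\le0\}$ is the *tangent horoball* at $x$. Our first uniqueness theorem involves only the position of these horoballs and no curvature inequality.

**Theorem 1:** *Let $\Sigma$ be a closed, connected, immersed hypersurface of $M$ with constant mean curvature $H(r)$. Suppose that some ball of radius $\log\cosh r$ is contained in all tangent horoballs of $\Sigma$. Then $\Sigma$ is a geodesic sphere of radius $r$.*

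**Proof:** Let $o$ be the centre of the ball. The assumption says that $e^{2b_x(o)}\le\cosh^{-2}r=\varepsilon$ for all $x\in\Sigma$. By Proposition 2 of Section 2 this is condition $(\star)$. Integrating the formula of Section 4 gives
$$\int_\Sigma f\,\mathcal Q(\Gamma)=0,$$
so $\Gamma=0$ by Theorem 1 of Section 5. By Proposition 1 of Section 3, $\Sigma$ is immersed in a geodesic sphere. The immersion is a covering of a simply connected manifold, hence a diffeomorphism. ∎

**Definition:** *A hypersurface is called horoconvex if $A\ge A_\infty=\mathrm{Id}+P$.*

This holds, for example, if all principal curvatures are at least $2$. The next two propositions are variants of familiar facts on convex hypersurfaces in Hadamard manifolds (compare [2]). We include their proofs.

**Proposition 1:** *A closed, connected, horoconvex hypersurface of constant mean curvature lies in each of its tangent horoballs.*

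**Proof:** Let $g(x)$ be the point at infinity of the ray $\exp_x(-t\nu)$. A vector $e$ lies in the kernel of $dg$ exactly when the Jacobi field with initial data $(e,-Ae)$ stays bounded, that is, when $Ae=A_\infty e$.

Consider a point of $\Sigma$ at maximal distance $R$ from some point of $M$. Since $A>0$, the normal there is the outer normal of the sphere of radius $R$, and $A\ge A_R>A_\infty$. The hypersurface $\Sigma$ is real analytic, being a solution of an analytic elliptic equation (see [13]). Hence $\det(A-A_\infty)\neq0$ on an open dense subset. By Sard's theorem, the points $x$ for which $g(x)$ is a regular value of $g$ are dense in $\Sigma$.

Fix such a point $x$. At a critical point of $b_x|_\Sigma$ the gradient of $b_x$ in $M$ is $\nu$ or $-\nu$. In the first case the point lies in $g^{-1}(g(x))$, and the Hessian $A_\infty-A$ is negative definite. In the second case the Hessian $A_\infty+A$ is positive definite. So $b_x|_\Sigma$ is a Morse function having only maxima and minima.

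Since $\Sigma$ is connected and $\dim\Sigma\ge2$, there is only one local maximum, namely $x$. Thus $b_x\le0$ on $\Sigma$. By continuity this holds for every $x\in\Sigma$. ∎

**Proposition 2:** *Let $o$ and $R$ be the centre and the radius of a smallest closed ball containing $\Sigma$. If a Busemann function $b$ satisfies $b\le0$ on $\Sigma$, then $b(o)\le-\log\cosh R$.*

**Proof:** Consider the unit vectors at $o$ pointing to the points of $\Sigma$ at distance $R$. By minimality of $R$, their convex hull contains $0$. Hence one of them, say $u$, satisfies $db(u)\ge0$.

The Hessian of $b$ is at least the identity on the orthogonal complement of its gradient, and it vanishes along the gradient. Therefore $\varphi(t)=e^{b(\exp_o tu)}$ satisfies $\varphi''\ge\varphi$ and $\varphi'(0)\ge0$. It follows that $1\ge\varphi(R)\ge\varphi(0)\cosh R$. ∎

**Theorem 2:** *Every closed, connected, immersed, horoconvex hypersurface of constant mean curvature in $\mathbb CH^n$, $\mathbb HH^n$ $(n\ge2)$ or $\mathbb OH^2$ is a geodesic sphere.*

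**Proof:** Take $o$ and $R$ as in Proposition 2. At a point of $\Sigma$ at distance $R$ from $o$ we have $A\ge A_R$, so $H\ge H(R)$. Consequently, $H=H(r)$ for some $r\le R$. Propositions 1 and 2 give
$$b_x(o)\le-\log\cosh R\le-\log\cosh r\qquad\text{for all }x\in\Sigma .$$
Hence Theorem 1 applies. ∎

**Corollary:** *Let $\Omega\subset M$ be a domain with smooth, non-empty boundary of constant mean curvature. If $\overline\Omega$ is an intersection of closed horoballs, then $\Omega$ is a geodesic ball or a horoball.*

**Proof:** A horoball has only one point at infinity. If $\Omega$ is unbounded, all the horoballs therefore have the same centre, and $\overline\Omega$ is a horoball. If $\Omega$ is bounded, it is a convex body with a supporting horoball at every boundary point. Its boundary is then connected and horoconvex, and Theorem 2 applies. ∎

**Remark:** The divergence formula of Section 4 holds for every hypersurface of constant mean curvature $H>m+2k$ and every point $o$. However, $\mathcal Q$ takes negative values at some points violating $(\star)$, for instance where $v=0$ and $s<0$. Extending Theorem 2 to all embedded hypersurfaces would therefore require an additional idea.
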